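\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\K}{\mathsf K}
\newcommand{\EM}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
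\DeclareMathOperator{\cores}{cor}

\title{Pfister numbers and generic splitting in $I^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quadratic forms, Pfister numbers, generic splitting varieties, algebraic cobordism, Morava $K$-theory}

\begin{document}

\begin{abstract}
Let $F$ be a field of characteristic different from $2$. The $n$-th power $I^n$ of the fundamental ideal of its Witt ring is additively generated by the $n$-fold Pfister forms. Karpenko found all dimensions of anisotropic forms in $I^n$. For $n\geq4$ it is an open question whether the dimension of such a form bounds the number of Pfister forms needed to write it. We prove such a bound for every $n$, over an extension of odd degree. It follows from our main result: in characteristic $0$, every class in $H^n(F,\Z/2)$ has a $2$-generic splitting variety. For a sum of $\ell$ symbols this variety can be chosen of dimension at most $4^{n+\ell}$. The proof combines Morava $K$-theory of gerbes with a computation of characteristic numbers of iterated Hilbert squares.
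\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a field of characteristic different from $2$, and let $\phi$ be a quadratic form whose Witt class lies in $I^n=I^n(F)$. The values that $\dim\phi$ can take for anisotropic $\phi$ were determined by N.~Karpenko \cite{Karpenko}, after work of Arason, Pfister, Hoffmann and Vishik. One would like to know next what the forms of a given dimension look like. The \emph{Pfister number} of $\phi$ is the least $N$ such that $[\phi]=\pm[\pi_1]\pm\dots\pm[\pi_N]$ with $n$-fold Pfister forms $\pi_i$.

\begin{question}[{see \cite{BRV} and \cite[\S5]{HOR}}]\label{question}
Is the Pfister number bounded in terms of $n$ and $\dim\phi$, independently of the field?
\end{question}

The answer is positive for $n\leq3$, although for $n=3$ the bound grows at least exponentially \cite{BRV}. For $n\geq4$ the question is recorded as open in \cite{HOR}, which also surveys the polynomial bounds known over iterated Laurent series fields. Bounds on symbol length under finiteness hypotheses on the field are due to Saltman \cite{Saltman} and Krashen \cite{Krashen}. We answer the question up to extensions of odd degree.

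\begin{thm}\label{pfister}
For all $n$ and $D$ there is an integer $N$ with the following property. If $F$ is a field of characteristic different from $2$ and $\phi$ is a form of dimension at most $D$ in $I^n(F)$, then the Pfister number of $\phi$ over some extension of $F$ of odd degree is at most $N$.
\end{thm}

We do not bound the degree of the extension. So Question \ref{question} is settled here for fields without proper extensions of odd degree, and not for all fields.

What makes the case $n=3$ accessible is that a Brauer class is split generically by a Severi--Brauer variety. We call a smooth projective $F$-variety $Z$ a \emph{$2$-generic splitting variety} of $\alpha\in H^n(F,\Z/2)$ if, for every field extension $E/F$, one has $\alpha_E=0$ exactly when $Z_E$ has a closed point of odd degree. For a symbol one can take a Pfister quadric. Rost's norm varieties play this role for symbols at odd primes \cite{SJ}, and classes of degree $2$ with other coefficients are treated in \cite{Krashen}. We know of no construction in the literature for arbitrary sums of symbols in higher degree.

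\begin{thm}\label{main}
Let $F$ have characteristic $0$ and let $n\geq1$. Every $\alpha\in H^n(F,\Z/2)$ has a connected $2$-generic splitting variety. If $\alpha$ is a sum of $\ell$ symbols, there is one of dimension at most $4^{n+\ell}$.
\end{thm}

The method is described in \S\ref{strategy}. Several of its ingredients come from elsewhere. Isotropy with respect to Morava $K$-theory was studied by Vishik \cite{Vishik-iso}, and Lavrenov and Sechin \cite{LS} relate Morava motives to Galois cohomology classes. The wreath product argument in Lemma \ref{cover} is that of Carmeli, Schlank and Yanovski \cite{CSY}. The cycle $\rho$ of \S\ref{dimension} goes back to Voevodsky and Rost \cite{Voevodsky,Rost}. The integrals over Hilbert squares in \S\ref{squares} are those behind Rost's degree formula and Vishik's symmetric operations \cite{Vishik-sym}.

\section{Notation and preliminary observations}

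Until \S\ref{numbers} all fields have characteristic $0$. Varieties are quasi-projective and need not be connected. Our data are always defined over a finitely generated subfield. We therefore assume that base fields are finitely generated over $\Q$, and embed them into $\C$ when necessary.

We write $k_*(F)=K^M_*(F)/2$. The \emph{length} of a class is the least number of symbols of which it is the sum. By the Milnor conjectures \cite{Voevodsky,OVV}, $k_*(F)$ is the graded Witt ring. It is also the mod $2$ cohomology of the absolute Galois group and of its maximal pro-$2$ quotient. Hence any finite set of classes and relations is inflated from a finite $2$-group. For a non-square $y$ we have the exact sequence
\begin{equation}\label{exact}
k_{j-1}(F)\xrightarrow{(y)}k_j(F)\to k_j(F(\sqrt y))\xrightarrow{\cores}k_j(F)\xrightarrow{(y)}k_{j+1}(F).
\end{equation}

Let $\sigma$ be a symbol of positive degree. One has $\sigma\cdot(c)=0$ if and only if $c$ is a value of the Pfister form of $\sigma$. A \emph{$\sigma$-sum of size $S$} is a sum of at most $S$ terms $(c)\theta$, where $c$ is such a value and $\theta$ is a symbol. By \cite[thm.~3.3]{OVV}, every class of positive degree killed by $\sigma$ is a $\sigma$-sum.

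Let $u$ be a point of a smooth connected variety $U$. A regular system of parameters at $u$ gives a homomorphism $F(U)^\times\to F(u)^\times$ extending the reduction of units, and a ring homomorphism on $k_*$. We call both \emph{specialization}. The same parameters give compatible specializations for finite \'etale covers of $U$.

In the other direction, an $E$-point of $U$ is the reduction of a point over a field $E((t_1))\dots((t_m))$ that lies over the generic point of $U$. We call this \emph{generic lifting}. A projective variety with a point of odd degree over this Laurent series field has one over $E$.

We write $\Omega^*$ for algebraic cobordism \cite{LM} and $\LL$ for the Lazard ring. For $U$ smooth and connected, the restriction $\Omega^*(U)\to\LL$ to the generic point is called the \emph{rank}. Its kernel consists of nilpotent elements, and every class is constant on a dense open subset. For a projective variety $V$, let $J(V)\subset\LL$ be the ideal generated by the smooth projective varieties mapping to $V$. By the generalized degree formula \cite[thm.~4.4.7]{LM},
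\begin{equation}\label{degree}
J(V)\text{ is generated by elements of dimension at most }\dim V.
\end{equation}

Let $h\geq2$ and $q=2^h$. Let $\fp_h$ be the kernel of the map $\LL\to\FF_2$ classifying the Honda formal group law, for which $[2](x)=x^q$. It contains every homogeneous element of dimension not divisible by $q-1$. It also contains the ideal $\fq_h$ generated by the coefficients of $x,\dots,x^{q-1}$ in the universal series $[2](x)$. The coefficient of $x^q$ is denoted $v_h$. We put $\K(U)=\Omega^*(U)/\fp_h$.

A smooth projective variety $V$ is \emph{$h$-isotropic} if $J(V)\not\subset\fp_h$. A finitely generated field extension is $h$-isotropic if a smooth projective model of it is.

\begin{lemma}\label{isotropic}
\begin{enumerate}
\item If $U'\to U$ is a projective morphism of smooth connected varieties with $h$-isotropic generic fiber, then the push-forward $\Omega^*(U')_{\fp_h}\to\Omega^*(U)_{\fp_h}$ is onto.
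\item Extensions of odd degree are $h$-isotropic. Towers and subextensions of $h$-isotropic extensions are $h$-isotropic.
\item Weil restrictions of $h$-isotropic varieties are $h$-isotropic.
\item Over a suitable $h$-isotropic extension, a given quadratic form has anisotropic part of dimension at most $2^h$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the image is an ideal containing an element of invertible rank. This gives independence of the model and (2). A Weil restriction is geometrically a product of conjugates, which gives (3). For (4), a form of dimension greater than $q$ has a subquadric of dimension $q-1$, whose class modulo $\fp_h$ is $\int_{\PP^q}[2](x)=1$.
\end{proof}

\section{Strategy of proof}\label{strategy}

We prove Theorem \ref{main} by induction on $n$. The induction step rests on bounds for the solutions of two linear problems in $k_*$. From now on, all constants depend on $n$ only. A function is \emph{quasi-polynomial} if it is bounded by $2^{(\log_2(x+2))^C}$ for a constant $C$. Such functions are closed under composition.

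\begin{dfn}
A \emph{problem of degree $d$ and length $\ell\geq1$} over a field $L$ is one of the following.
\begin{itemize}
\item[(D)] A symbol $\sigma\in k_r(L)$, where $r\geq1$ and $r+d\leq n$, and a class $b\in\sigma k_d(L)$ of length at most $\ell$. A \emph{solution of size $S$} over $E/L$ is a class $z\in k_d(E)$ of length at most $S$ with $b_E=\sigma z$.
\item[(A)] A symbol $\sigma\in k_1(L)$ and a class $\gamma\in k_d(L)$ of length at most $\ell$ with $\sigma\gamma=0$, where $1\leq d\leq n$. A \emph{solution of size $S$} over $E/L$ is an expression of $\gamma_E$ as a $\sigma$-sum of size $S$.
\end{itemize}
\end{dfn}

Every problem has a solution over $L$ of some size. If $d=0$ or $\sigma=0$, it has one of size $\ell$.

\begin{thm}\label{short}
Assume that all classes of degrees $1,\dots,n$ have $2$-generic splitting varieties. Then every problem of length $\ell$ has, over an extension of odd degree, a solution of size quasi-polynomial in $\ell$.
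\end{thm}

This is proved by induction on $d$, in four steps.

In \S\ref{gerbes} we find a solution of size polynomial in $h$ over an $h$-isotropic extension. Using quadratic forms, we can take this extension to be the function field of a variety $V$ of dimension roughly $4^h$.

In \S\ref{dimension} we bound the dimension of a $2$-generic splitting variety, assuming that one exists. It follows that a solution over an $H$-isotropic extension descends to an extension of odd degree once $H$ exceeds a constant times its size plus $\ell$. The solution of the first step is too large for this.

In \S\ref{squares} we construct families of finite covers mapping to $V$ on which a high power of the Euler class $\eps$ of the cover has a non-trivial integral. The exponent can be as large as $2^{h-2}$.

In \S\ref{descent} we descend a solution from such a cover to its base. We pass to subvarieties of the base on which the entries of the solution come from the base, as in the Borsuk--Ulam theorem. This uses up a power of $\eps$, but the exponent is only polynomial in $H$. So $H$ may be much larger than $h$, and the second step applies.

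\section{Cycles on gerbes}\label{gerbes}

We write $K(h)^*$ for topological Morava $K$-theory at the prime $2$, with $v_h=1$. Classes coming from complex cobordism or from Morava $E$-theory are central in it. A space is \emph{$2$-finite} if it has finitely many components and finitely many non-trivial homotopy groups, all of them finite $2$-groups. We use the following facts.

\smallskip
(T1) A map $p$ with $2$-finite fibers has a push-forward $p_!$, compatible with composition, base change, Gysin maps and the projection formula. Every fiberwise homology class of $p$ has the form $p_!(c\cdot-)$ for a unique cohomology class $c$. For $Y$ connected and $2$-finite, $K(h)^*(Y)$ is a finite local ring and $K(h)_*(Y)$ is the free module over it generated by $\int_Y$ \cite{HL}.

\smallskip
(T2) Let $|Y|$ be the homotopy cardinality of the space of maps $(S^1)^h\to Y$. It lies in $\Z_{(2)}$, and $\int_Y1=|Y|\bmod2$; see \cite{Lurie} and \cite[thm.~A]{BCSY}. On $B\Z/2$ the integral is $\Res f(x)\omega/[2](x)$, where $\omega$ is the invariant differential. (This is the character formula $\frac12\sum_{[2](x)=0}f(x)$.)

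\smallskip
(T3) Let $\EM_j=K(\Z/2,j)$. The algebras $K(h)_*(\EM_j)$ form a Hopf ring, whose product $\circ$ comes from the cup product. Let $\beta_k\in K(h)_*(\EM_1)$, $k<q$, be the basis dual to the $x^k$, and put $a_i=\beta_{2^i}$. Then $a_i\circ a_i=0$. For $I\subset[0,h-1]$, let $a_I$ be the $\circ$-product of the $a_i$, $i\in I$. The square-free monomials in the $a_I$ with $\#I=j$ form a basis of $K(h)_*(\EM_j)$. One has $a_I^2=0$ if $h-1\notin I$, and otherwise $a_I^2=a_{I+1\bmod h}$. The $a_I$ with $0\in I$ form a basis of the primitive elements. See \cite[\S9]{RW} and, for the prime $2$, \cite[appendix]{JW}.

\begin{lemma}\label{cover}
Every $2$-finite space $Y$ receives a map $p$ from a finite disjoint union of classifying spaces of finite $2$-groups such that $p_!(1)=1$.
\end{lemma}

\begin{proof}
Let $Y$ be connected and $m$-truncated, $m\geq2$. By induction it suffices to find such a map from an $(m-1)$-truncated $2$-finite space.

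Let $A\to Y$ have fiber $P$, with $A$ an $(m-1)$-truncated $2$-finite space. Then $(A\times_YA)_{h\Z/2}$ is again $(m-1)$-truncated. Its fiber $P'$ over $Y$ satisfies
$$|P'|=\tfrac12\big(|P|^2+(q-1)|P|\big),$$
as one sees by summing over the homomorphisms $\Z^h\to\Z/2$. If $|P|$ is even and non-zero, this lowers its $2$-adic valuation by one. Starting with $A$ a point, we reach a map with $|P|$ odd. For this map $p_!(1)$ is $1$ plus a nilpotent element. Its $2^k$-fold fiber power is as required for large $k$.
\end{proof}

Let a finite $2$-group $G$ act on a smooth $F$-variety $X$. Choose a faithful representation $W$ over $\Q$ and put $X_m=(X\times\mathrm{Inj}(W,\Aff^m))/G$. For any representation $W'$, the class $x=c_1(\cO(1))$ on the bundle $\PP(W')$ over $X_m$ is nilpotent in $\K$, of order bounded in terms of $G$ and $W'$. Indeed, $\cO(|G|)$ descends to $\PP(W')/G$, and its first Chern class is a power of $x$. In particular, Chern classes of representations are nilpotent.

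The non-injective maps $W\to\Aff^m$ are the image of the zero locus of a section of $\cO(1)^m$ over $\PP(W)$. So removing them does not change $\K$ when $m$ is large in terms of $G$ and $W$. By the usual double fibration argument, $\K(X_m)$ is then independent of $W$ and $m$. We denote it $\K_G(X)$. It has a realization map to $K(h)^*(X(\C)_{hG})$.

\begin{lemma}\label{push}
Let $G'\to G$ be a homomorphism of finite $2$-groups and let $X'\to X$ be an equivariant projective morphism of smooth varieties. There is a $\K_G(X)$-linear map $\K_{G'}(X')\to\K_G(X)$ whose realization is the topological push-forward.
\end{lemma}

\begin{proof}
If $G'\to G$ is injective, we have an ordinary projective push-forward. So we may assume that $X'=X$ and $G=G'/C$, with $C$ central of order $2$. Take a representation $W$ of $G'$ on which $C$ acts by $-1$ and whose Euler class vanishes. Put $P=X\times\PP(W)$ and $P'=X\times\PP(W\oplus W)$, and let $\lambda=c_1(\cO(2))$. By localization,
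$$\K_{G'}(X\times(W\setminus0))=\K_G(P)/(\lambda),$$
and similarly for $P'$. The class $[P]\in\K_G(P')$ pulls back to the Euler class of $W$, so $[P]=\lambda u'$ for some $u'$. Let $u=u'|_P$. Then $\lambda u$ is the Euler class $e$ of $W\otimes\cO(1)$, which is zero on $P$. For $f\in\K_{G'}(X)$, lift its restriction to $\tilde f\in\K_G(P)$ and push $u\tilde f$ forward to $\K_G(X)$. This is well defined and linear.

Topologically, $u$ lifts through the Gysin sequence to the circle bundle of $\cO(2)$, which is a bundle of lens spaces over $X(\C)_{hG}$. By Poincar\'e duality, our map is the evaluation on a fiberwise homology class of $p\colon X(\C)_{hG'}\to X(\C)_{hG}$. By (T1) this class is $p_!(c\cdot-)$.

To see that $c=1$, we may make the base change along $p$ itself, since $c$ is recovered by restricting to the diagonal. The gerbe becomes trivial, so $\lambda=[2](x)=x^q$ and $u=e(x)/x^q$. By Quillen's residue formula for projective bundles, our class sends $f(x)$ to $\Res fu\omega/e=\Res f\omega/[2](x)$. By (T2), $c=1$.
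\end{proof}

\begin{prop}\label{unit}
Let $G_0\to\Gamma$ be a homomorphism of finite $2$-groups, let $\tilde U\to U$ be a $\Gamma$-torsor over a smooth connected variety, and let $f\in\K_{G_0}(\tilde U)$. Let $Y\to BG_0$ be a map from a $2$-finite space, and let $Y_0$ be the fiber of $Y\to B\Gamma$. Restrict $f$ to $Y_0$ using a complex point of $\tilde U$, and assume that $\int_{Y_0}f\neq0$.

Then there are a finite $2$-group $G$ and a map $BG\to Y$ such that the push-forward $\K_G(\tilde U)\to\K(U)$ is onto. In particular, the pull-back is injective, over $U$ and over every open subset of $U$. If $U=\Spec F$, the torsor lifts to a $G$-torsor over an $h$-isotropic extension of $F$.
\end{prop}

\begin{proof}
Apply Lemma \ref{cover} to $Y$. For one of the components $BG$, the integral of $f$ over the fiber of $BG\to B\Gamma$ is non-zero. So the push-forward of $f$ to $\K(U)$ has rank $1$ and is a unit.

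Let $U=\Spec F$. Put $P=\tilde U\times\PP(W\oplus1)$, with $W$ faithful, and let $S$ be a smooth projective model of $P/G$. Choose a smooth equivariant birational modification $X\to P$ that maps to $S$. The push-forwards $\K_G(X)\to\K_G(P)\to\K_G(\tilde U)\to\FF_2$ are onto. By realization, their composite equals the push-forward through $\K(S)$. So some component of $S$ is $h$-isotropic, and $P\to P/G$ gives the torsor over its function field.
\end{proof}

Put $T_1=\EM_1$ and $T_j=(\EM_1\times T_{j-1})^h$. Let $\psi_1$ be the identity, and define $\psi_j\colon T_j\to\EM_j$ as $\sum_mw_m\cdot\psi_{j-1}(t_m)$. The ring $K(h)^*(T_j)$ is generated by first Chern classes of characters.

\begin{lemma}\label{torus}
For $1\leq j\leq h$ there is $f\in K(h)^*(T_j)$ with $\psi_{j!}(f)=1$.
\end{lemma}

\begin{proof}
By (T1) we must show that $\psi_j$ is onto in homology. By induction it suffices to treat $(\EM_1\times\EM_{j-1})^h\to\EM_j$.

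Give $a_I$ the weight $\|I\|=\sum_{i\in I}2^i$ and filter by weight. The associated graded algebra is the exterior algebra on the $a_I$. Modulo lower weight, $\beta_k$ is the product of the $a_i$ over the binary digits of $k$, and its coproduct is $\sum\beta_i\otimes\beta_{k-i}$. So the Hopf ring identities show that $\circ$ and the coproduct respect the filtration. Hence the maximal ideal of cohomology lowers the weight, and any element of top weight generates $K(h)_*(\EM_j)$ over cohomology. We need one such element in the image.

For $0\leq m<h$, let $x_m$ be the product of the $a_{I\setminus m}$ over the $j$-element sets $I$ with $\min I=m$. Let $k_m$ be $2^m$ times the number of these sets, so that $k_m\leq2^{h-1}$. The element $\prod_m\beta_{k_m}\circ x_m$ is in the image. By distributivity it is a sum of products $\prod_I\beta_{k(I)}\circ a_{I\setminus\min I}$ with $\sum_{\min I=m}k(I)=k_m$.

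Each product has as many factors as there are generators, so in the exterior algebra only the linear parts of the factors matter. A non-zero term therefore has $k(I)=2^{i(I)}$, and $I\mapsto(I\setminus\min I)\cup\{i(I)\}$ is a permutation. The condition on $k_0$ forces $i(I)=0$ whenever $\min I=0$. This uses up all sets containing $0$, so the condition on $k_1$ forces $i(I)=1$ whenever $\min I=1$, and so on. Exactly one term remains, and it is $\prod a_I$.
\end{proof}

\begin{cor}\label{slices}
\begin{enumerate}
\item Let $1\leq j\leq h$. Over a suitable $h$-isotropic extension, a given class in $k_j(F)$ has length at most $h^{j-1}$ and is a sum of $h$ terms $(w)\theta$ with $\theta\in k_{j-1}$.
\item Over a suitable $h$-isotropic extension, a given element of $I^m(F)$ is a sum of $h^{2m}$ terms $\pi\otimes\chi$, where $\pi$ is an $m$-fold Pfister form and $\dim\chi\leq2^h$.
\end{enumerate}
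\end{cor}

\begin{proof}
(1) The class is inflated from a map $B\Gamma\to\EM_j$. Apply Proposition \ref{unit} to $Y=B\Gamma\times_{\EM_j}T_j$ and the class of Lemma \ref{torus}.

(2) For $m=0$ this is Lemma \ref{isotropic}(4). For $m\geq1$, apply (1) successively in degrees $m,\dots,h$. The element becomes a sum of $h^2$ terms in $\langle1,-w\rangle I^{m-1}$ plus an element of $I^{h+1}$. The latter can be made zero by Lemma \ref{isotropic}(4) and the Arason--Pfister theorem. Conclude by induction on $m$.
\end{proof}

\begin{prop}\label{annihilator}
Let $\sigma\in k_r(F)$ be a symbol and let $z\in k_d(F)$ satisfy $\sigma z=0$, where $r,d\geq1$ and $r+d\leq n\leq h$. Over a suitable $h$-isotropic extension, $z$ is a $\sigma$-sum of size $O(h^n)$.
\end{prop}

\begin{proof}
Choose a Galois extension $M/F$ with finite $2$-group $\Gamma$ such that $\sigma$ and $z$ come from $H^*(\Gamma)$ and $\sigma z=0$ there. Let $A\to B\Gamma$ be the fiberwise homotopy kernel of $\sigma\colon\EM_d\to\EM_{d+r}$. It is a bundle of abelian groups with fiber $A_0=\EM_d\times\EM_{d+r-1}$, and $z$ lifts to a section of it. By Lemma \ref{cover} there is $a\colon BG\to A$ such that $a_!(1)$ is a unit.

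Let $P=\PP(W\oplus1)_M$, with $W$ a faithful representation of $G$, and let $E$ be the function field of $P/G$. Over $E$, the map $a$ gives a class in $k_d(E)$ killed by $\sigma$, and this class is a $\sigma$-sum. So there is a finite $2$-group quotient $G'\to G$ of the Galois group of $E$ such that, over $B\Gamma$,
$$a|_{BG'}=\alpha_0+\alpha_1+\dots+\alpha_N\colon BG'\to A.$$
Here $\alpha_0$ has image zero in $H^d(G')$. For $i\geq1$, the image of $\alpha_i$ is a product of $d$ characters, the first of which is killed by $\sigma$ in $H^*(G')$.

Let $X'\to P$ be a smooth projective equivariant model of the $G'$-extension of $E$. The push-forward $\K_{G'}(X')\to\K_G(P)$ sends $1$ to an element of rank $1$, so it is onto. Hence there is $f\in\K_{G'}(\Spec M)$ whose realization pushes forward to $1$ on the fiber of $BG\to B\Gamma$.

For $S\subset[0,N]$ put $\alpha_S=\sum_{i\in S}\alpha_i$. Let $\mu_S\in K(h)_*(A_0)$ be the image under $\alpha_S$ of the homology class $\int f\cdot-$ on the fiber of $BG'\to B\Gamma$. Then $\mu_{[0,N]}$ generates $K(h)_*(A_0)$ over cohomology. Choose $S$ minimal such that $\mu_S$ is a generator.

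By the K\"unneth formula, $\sum_{S'\subset S}\mu_{S'}$ lies in the $\#S$-th power of the augmentation ideal of the Pontryagin ring $K(h)_*(A_0)$. The sum is non-zero, since the non-generators form a subspace. By (T3), this ideal has at most $2h^n$ generators, whose $2^n$-th powers vanish. So $\#S=O(h^n)$.

Finally, let $Y$ be the fiber product of $\alpha_S\colon BG'\to A$ with the section lifting $z$. Since $\mu_S$ is a generator, $\int_{Y_0}f\neq0$. Proposition \ref{unit} gives the result.
\end{proof}

\section{Dimension of a generic splitting variety}\label{dimension}

\begin{prop}\label{bound}
If a sum $\gamma\in k_n(F)$ of $\ell$ symbols has a $2$-generic splitting variety, then it has a connected one of dimension at most $4^{n+\ell}$.
\end{prop}

We may assume that $\gamma\neq0$ and $d=n-1\geq1$. Fix a cocycle representing $\gamma$, inflated from a finite $2$-group $\Gamma_0$. A \emph{trivialization} on an $F$-scheme $X$ is a homotopy class of null-homotopies of this cocycle in $R\Gamma_{\text{\'et}}(X,\Z/2)$. If trivializations exist, they form a torsor under $H^d_{\text{\'et}}(X,\Z/2)$.

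\begin{lemma}\label{glue}
Let $p_0,p_1\colon R\to X$ be morphisms of smooth affine varieties, and let $\iota$ be a trivialization on $X$ with $p_0^*\iota=p_1^*\iota$. Then $\iota$ is the pull-back of a trivialization along a morphism $i\colon X\to Y$ to a smooth variety, such that $ip_0$ and $ip_1$ are joined by a chain of $\Aff^1$-homotopies.
\end{lemma}

\begin{proof}
Add to $R$ a copy of $X$ on which both maps are the identity. Choose closed embeddings $X\subset\Aff^a$ and $R\subset\Aff^b$. Let $S\subset\Aff^{a+b+1}$ be the union of $X\times\Aff^b\times\{0,1\}$ and the cylinder
$$\{((1-\lambda)p_0(r)+\lambda p_1(r),\,r,\,\lambda)\}\simeq R\times\Aff^1.$$
The pull-backs of $\iota$ to the two pieces agree on their intersection, so they glue by the Mayer--Vietoris sequence. A henselian pair and its closed subscheme have the same torsion \'etale cohomology \cite{Gabber}. So the trivialization extends to an \'etale neighborhood $Y$ of $S$.

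Let $i_0,i_1\colon X\to Y$ be the inclusions of the two ends. The cylinder joins $i_0p_0$ to $i_1p_1$, and the added copy of $X$ joins $i_0$ to $i_1$.
\end{proof}

We also need some operations. For smooth $X$ we identify $H^d_{\text{\'et}}(X,\Z/2)$ with the motivic cohomology group $H^{d,d}(X)$ modulo $2$, and write $\Ch$ for Chow groups modulo $2$. The Milnor operations give an additive operation
$$\rho=Q_{d-1}\cdots Q_0\colon H^{d,d}(X)\to\Ch^{2^d-1}(X).$$

For a set $I$ of $d$ non-negative integers we define $\rho_I$, with values in $\Ch^{\|I\|}$, recursively. Put $\rho_{[0,d-1]}=\rho$. Otherwise let $m\leq d-1$ be the least non-negative integer not in $I$, and obtain $I^-$ by lowering by one each element of $I$ greater than $m$. Using the Steenrod operations, put
\begin{equation}\label{recursion}
\rho_I=S^j\rho_{I^-},\qquad j=\|I^-\|-(2^m-1).
\end{equation}
In particular $\rho_I^2=\rho_{I+1}$. On a product of $d$ characters with first Chern classes $t_1,\dots,t_d$, the Cartan formula shows that $\rho_I$ takes the value $\det(t_a^{2^i})_{a,\,i\in I}$.

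\begin{proof}[Proof of Proposition \ref{bound}]
Choose a $2$-generic splitting variety $Z$ of minimal dimension $D$, with as few $D$-dimensional components as possible. Let $Z_1$ be one of them, with generic point $\eta$ and function field $L$. A closed subset of $Z$ not containing $\eta$ has no point of odd degree over $L$. Otherwise we could replace $Z_1$ by resolutions of finitely many of its proper subvarieties, or omit it.

Choose $h>d$ with $q-1>D$. By \eqref{degree}, for every dense open $U\subset Z_1$ the degree maps on $Z_L$ induce maps $\K(U_L)\to\FF_2$ and $\Ch_0(U_L)\to\FF_2$.

Choose $U$ with a trivialization $\iota$ inflated from a finite $2$-group $G\to\Gamma_0$. We write $z,z'$ for points of $U$ and put $\beta=\iota-\iota(\eta)\in H^d(U_L)$.

\medskip\noindent
{\bf Step 1: some monomial in the $\rho_I(\beta)$ has odd degree.}
Let $T$ be the product of copies of $(\Aff^q\setminus0)/\mu_2$ that approximates $T_d$. It carries the class $\psi=\psi_d$, and has a rational point $0$ at which the torsors are trivial. We have $\K(T)=K(h)^*(T_d)$.

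The class $\iota(z)-\iota(z')$ on $U\times U$ is inflated from $G\times_{\Gamma_0}G$. Lemma \ref{torus} and Proposition \ref{unit} give a smooth variety $R_1\to U\times U\times T$ on which $\iota(z)-\iota(z')=\psi(t)$. Moreover, $\K(U_L)$ injects into $\K$ of the fiber $z'=\eta$ of $R_1$. Let $R_2\to T\times T$ approximate a cover of $T_d\times_{\EM_d}T_d$ as in Lemma \ref{cover}.

If $f\in\K(T)$ has equal pull-backs to $R_2$, then $f\in\psi^*K(h)^*(\EM_d)$. Indeed, the two pull-backs to $T_d\times_{\EM_d}T_d$ are then equal. Taking $f_0$ with $\psi_!f_0=1$, we get $f=\psi^*\psi_!(ff_0)$ by base change.

Apply Lemma \ref{glue} to $X=U\times T$, with the trivialization $\iota(z)+\psi(t)$, and to the relations
\begin{gather*}
(z,t)\sim(z',0)\ \text{ and }\ (z',t)\sim(z,0)\quad\text{on }R_1,\\
(z,t)\sim(z,t')\quad\text{on }U\times R_2.
\end{gather*}
To make the varieties affine we use Jouanolou's device, which does not change cobordism. We get a smooth $Y$ with a trivialization $\iota_Y$. Classes pulled back from $Y$ respect the three relations.

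Since $\gamma$ vanishes on $Y$, the variety $Z$ has points of odd degree over the generic points of $Y$. Their closures give $g\in\K(Z\times Y)$ whose push-forward to $Y$ has rank $1$. So $\zeta=g(z;\eta,0)\in\K(U_L)$ has degree $1$. After shrinking $U$, the class $g(z;z,t)\in\K(U)\otimes\K(T)$ is a class $f(t)\in\K(T)$.

For $0\in I\subset[0,h-1]$, lift $\rho_I(\iota_Y-\iota(\eta))$ to $x_I\in\Omega^{\|I\|}(Y_L)$. By the relation on $R_2$, the classes $f(t)$ and $x_I(\eta,t)$ come from $K(h)^*(\EM_d)$. Restricted to a single product of $d$ characters, $x_I(\eta,t)$ is $\det(t_a^{2^i})$ plus terms of degree at least $q$. So these classes are dual to the primitive elements $a_I$, and they generate the algebra $K(h)^*(\EM_d)$. Write $f=P(x_I(\eta,t))$ for a polynomial $P$.

On the fiber $z'=\eta$ of $R_1$ we now have
$$\zeta=f(t)=P(x_I(\eta,t))=P(x_I(z,0)).$$
By injectivity, $\zeta=P(x_I(z,0))$ in $\K(U_L)$. So some monomial in the $x_I(z,0)$ has degree $1$. Since $D<q-1$, its codimension is $D$. The same monomial in the $\rho_I(\beta)$ then has odd degree.

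\medskip\noindent
{\bf Step 2: the class $\rho(\beta)$ extends to $Z$ over every splitting field.}
Let $\mathcal X$ be the \v Cech simplicial scheme of $Z$. The class $\gamma$ comes from some $\delta\in H^{n,d}(\mathcal X)$ \cite[\S2]{OVV}. Put $b=2^d-1$ and $\mu=Q_{d-1}\cdots Q_0\delta\in H^{2b+1,b}(\mathcal X)$. Since $H^{2b+1,b}(Z)=0$, we may fix a null-homotopy of $\mu$ on $Z$.

If $\gamma_E=0$, then $\mathcal X_E$ has the motivic cohomology of $\Spec E$, so $\mu_E$ has a unique null-homotopy on $\mathcal X_E$. The difference of the two null-homotopies is a class $r_E\in\Ch^b(Z_E)$, compatible with extensions of $E$.

The map $H^{n,d}(U)\to H^n_{\text{\'et}}(U)$ is injective and $H^{d,d}(U)=H^d_{\text{\'et}}(U)$. So $\iota$ gives a null-homotopy of $\delta$ on $U$, and hence one of $\mu$. It follows that $r_L|_U-\rho(\beta)$ is defined over $F$. After shrinking $U$ it is zero. Define $r_I$ from $r$ by the rule \eqref{recursion}. By Step 1, a monomial in the $r_I$ has odd degree on $Z_1$.

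This monomial is defined over every splitting field. So $Z_1$ is itself $2$-generic, and after any extension of $F$ so is one of its components.

\medskip\noindent
{\bf Step 3: the bound.}
Since $r_I^2=r_{I+1}$, we may assume that the monomial is square-free. We use Vishik's theorem \cite[thm.~3.1]{Vishik-gen}: if $Q$ is a smooth quadric and $y\in\Ch^c(Z_{\bar F})$ is defined over $F(Q)$, then $S^j(y)$ is defined over $F$ for $j>c-\lfloor(\dim Q+1)/2\rfloor$. For an $n$-fold Pfister quadric the condition is $j>c-(2^d-1)$. It holds in \eqref{recursion}.

The class $r_{\bar F}$ is defined over the function field of the product of the $\ell$ Pfister quadrics of $\gamma$. If $\max I\geq d-1+\ell$, the recursion for $r_I$ has at least $\ell$ steps, so $(r_I)_{\bar F}$ is defined over $F$. Such an $r_I$ cannot occur in the monomial. If it did, a proper closed subset of $Z_1$ would have a zero-cycle of odd degree over $L$. Thus $D$ is a sum of $\|I\|$ over distinct subsets $I$ of $[0,d+\ell-2]$, and $D\leq4^{n+\ell}$.
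\end{proof}

\section{Cycles on Hilbert squares}\label{squares}

For a finite flat cover $Z\to Y$ of positive degree with algebra $\cA$, let $\eps\in\Omega^*(Y)$ be the Euler class of the vector bundle $\cA/\cO$. Fix a smooth projective variety $V$ and an integer $g\geq1$.

\begin{dfn}
Let $\cT(k,\delta)\subset\LL$ be the ideal generated by the elements $\int_Y\eps^g$ of dimension at most $\delta$. Here $Y$ is smooth, projective and connected, $Z\to Y$ has degree at most $2^k$, and $Z$ admits a morphism to $V$. We put $\cT(k)=\bigcup_\delta\cT(k,\delta)$.
\end{dfn}

We have $\cT(0)=J(V)$. Since covers can be pulled back, $\cT(k,\delta)$ contains every homogeneous element $\int_Y\eps^gf$ of dimension at most $\delta$, with $f\in\Omega^*(Y)$. So it is stable under the Landweber--Novikov operations.

Let $\Phi$ be a formal group law over a complete valuation ring with real valuation $\nu$. For an ideal $J\subset\LL$, let $\nu_\Phi(J)$ be the least valuation of the image of an element of $J$. Let $t\neq0$ be a point of order $2$ of $\Phi$. The quotient law $\Phi/t$ is the one for which $\varphi(x)=x\cdot(x+_\Phi t)$ is a homomorphism $\Phi\to\Phi/t$. It is defined over the same ring \cite{Lubin}.

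\begin{lemma}\label{isogeny}
If $c\geq g$ and $\delta'\geq\max(\delta,2\delta-c)$, then
$$\nu_\Phi(\cT(k+1,\delta'))\leq\nu_{\Phi/t}(\cT(k,\delta))+c\,\nu(t).$$
\end{lemma}

\begin{proof}
Take a generator $x=\int_Ye(\cE)$ of $\cT(k,\delta)$, where $\cE=(\cA/\cO)^{\oplus g}$ and $e$ denotes the Euler class. Let $Y^{[2]}$ be the Hilbert square, let $\cE^{[2]}$ be the tautological bundle, and put $w=c_1(\cO^{[2]}/\cO)$. The algebra $\cA^{[2]}$ defines a cover of $Y^{[2]}$ of twice the degree, which maps to $V$. Its class $\eps$ is $w\cdot e((\cA/\cO)^{[2]})$. Hence
$$b_i=\int_{Y^{[2]}}w^ie(\cE^{[2]})\in\cT(k+1,\delta')\qquad\text{for }i\geq c.$$

The divisor $\PP(T_Y)\subset Y^{[2]}$ has class $[-2](w)=\sum\alpha_mw^m$. On it, $w$ restricts to $c_1(\cO(1))$, and $\cE^{[2]}$ to an extension of $\cE$ by $\cE\otimes\cO(1)$. For the moment let $t$ be a variable, viewed as the first Chern class of a line bundle $\mathcal L$. Quillen's residue formula gives
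$$\sum_m\alpha_mb_{i+m}=\Res t^iX(t)\,\omega(t)\,dt,\qquad X(t)=\int_Y\frac{e(\cE)\,e(\cE\otimes\mathcal L)}{e(T_Y\otimes\mathcal L)}\in\LL((t)).$$
These equalities for $i\geq c$ say that
$$t^c\omega(t)X(t)-[-2](t)\sum_{i\geq c}b_it^{c-i-1}$$
is a power series. Its coefficients lie in $\cT(k+1,\delta')$, since those of $X(t)$ lie in $\cT(k,\delta)$.

By the Riemann--Roch formula for the change of orientation $\varphi$, the series $X(t)$ is the value of $x$ on the universal law transported by $\varphi$. Now specialize to $\Phi$ and to the point $t$. The second term vanishes, $\omega(t)$ is a unit, and $X(t)$ becomes the value of $x$ on $\Phi/t$.
\end{proof}

\begin{prop}\label{climb}
Let $g\leq q/4$ and $\delta\leq q^3/4$, where $q=2^h$. Assume that $\cT(k,\delta)\not\subset\fq_h$.
\begin{enumerate}
\item If $\delta<q-1$, then $\cT(k,\delta)$ contains an odd integer.
\item If $q-1\leq\delta\leq q^2/2$, then $\cT(k+1,2\delta-q/4)\not\subset\fq_{h+1}$.
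\item If $\delta>q^2/2$, then $\cT(k+2,4\delta-q^2/2)\not\subset\fq_{h+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
A homogeneous element of $\cT(k,\delta)\setminus\fq_h$ of least dimension is primitive modulo $\fq_h$. By Landweber's theorem \cite{Landweber} it is congruent to $v_h^j$, and $j\leq\delta/(q-1)$. This gives (1).

Let $\Phi$ be a law over $\FF_2[[u]]$ that sends $\fq_h$ to $0$ and $v_h$ to $u$, and has reduction of height $h+1$. Normalize $\nu(u)=1$. The series $[2](x)$ is a series in $x^q$ of Weierstrass degree $2q$ in $x$. So over a finite extension there is a point $t_1$ of order $2$ with $\nu(t_1)=1/q$.

Put $\Phi_1=\Phi/t_1$. Comparing lowest terms in $\varphi\circ[2]=[2]\circ\varphi$, we see that $\Phi_1$ has the same shape, with $v_h$ sent to $ut_1^{1-q}$. This has valuation $1/q$. Repeating, we get $\Phi_2=\Phi_1/t_2$, for which $t_2$ and $v_h$ have valuation $1/q^2$.

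In case (2), apply Lemma \ref{isogeny} with $c=q/4$. The new ideal has $\nu_\Phi\leq j/q+1/4<1$. In case (3), apply it to $\Phi_1$ with $c=q^2/4$, and then to $\Phi$ with $c=q/4$. The new ideal has $\nu_\Phi\leq j/q^2+1/2<1$. Since $\Phi$ is defined over $\FF_2[[u]]$, in both cases $\nu_\Phi=0$. But $\fq_{h+1}$ maps into $(u)$.
\end{proof}

\begin{cor}\label{rounds}
Let $g\leq2^{h-2}$, and let $\kappa,\lambda$ be positive integers.
\begin{enumerate}
\item Suppose that $J(V)\setminus\fq_h$ has an element of dimension at most $\kappa4^h$, where $\kappa\leq2^{h-2}$. Then for every $s\geq0$ there is $h'\geq h+s$ such that $\cT(16\kappa+s)\setminus\fq_{h'}$ has an element of dimension at most $2^{h+8\kappa}\cdot2^{h'}$.
\item Suppose that $J(V)\setminus\fq_h$ has an element of dimension at most $\lambda2^h$, where $\lambda\leq2^{h-1}$. Then $\cT(8\lambda)$ contains an odd integer.
\end{enumerate}
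\end{cor}

\begin{proof}
Cases (2) and (3) of Proposition \ref{climb} both double $q$. Case (3) lowers $\delta/q^2$ by $1/8$, so it occurs at most $8\kappa$ times. Case (2) preserves the inequality $\delta\leq q^2/2$ and lowers $\delta/q$ by $1/8$. For the first statement, use case (3) as long as it applies, and then case (2) $s$ times, stopping if an odd integer appears. For the second, use case (2) until case (1) applies.
\end{proof}

\section{Descent along covers}\label{descent}

Fix a problem of degree $d\geq1$ and length $\ell$ over $L$. In this section we \emph{assume} the conclusion of Theorem \ref{short} for all problems of smaller degree.

A smooth projective $L$-variety \emph{carries size $S$} if there is a solution of size $S$ over the function field of each of its components. By specialization there is then such a solution over each of its residue fields. Let $J_S\subset\LL$ be the union of the ideals $J(V)$ for all such varieties $V$.

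\begin{prop}\label{round}
There is a quasi-polynomial function $f$ with the following property. Let $V$ carry size $S$, let $k\geq0$, and let $H\geq\max(n,2)$. Put $S'=f(\ell+S+k)$. If $g\geq S'H^n$, then $\cT(k)\subset J_{S'}\LL_{\fp_H}$.
\end{prop}

We first treat \'etale covers. Let $U$ be a smooth connected $L$-variety with function field $E$. Let $Z\to U$ be a finite \'etale cover with algebra $\cA$ and class $\eps$.

We say that a property can be \emph{achieved at cost $c$} if $\eps^c$ lies in the sum of the images of the push-forwards $\Omega^*(U')_{\fp_H}\to\Omega^*(U)_{\fp_H}$. Here $U'\to U$ runs over the projective morphisms from smooth connected varieties on which the property holds. Covers are pulled back to $U'$. Elements and classes over their function fields are transported by specialization, so all identities already obtained remain true. We keep the old notation for the new data. By the projection formula, costs of successive steps add up. A birational modification costs nothing.

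A finite \'etale cover of $U$ of $2$-power degree, with algebra $\cA'$, is \emph{admissible} if $\cA'/\cO$ is isomorphic to a subbundle of $\cA/\cO$. Its Euler class then divides $\eps$. We also call its generic fiber $M$ admissible. Intermediate covers of an admissible cover are admissible. If $M_1(\sqrt y)$ is admissible and quadratic over $M_1$, then so is $M_1(\sqrt{-y})$, since the two bundles are isomorphic.

Suppose that an admissible $M$ is not a field, or contains a root of unity outside $E$. Then $\cA'/\cO$ has a nowhere vanishing section, so $\eps=0$ and anything is achieved at cost $1$. If $\sigma_E=0$, we have a solution of size $\ell$. In these cases we stop. So we may always assume that none of them occurs.

An element $b\in M^\times$ is \emph{radical} if $b^{2^e}\in E$ for some $e$. The field $M$ is radical if such elements generate it. Since $M$ has no new roots of unity, Kneser's theorem \cite{Kneser} says that the group $X(M)$ of radical elements modulo $E^\times$ then has order $[M:E]$. Specialization does not change $X(M)$: an element of order $2$ generates a quadratic subcover, and its specialization still changes sign under the involution.

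\begin{lemma}\label{moves}
Let $M$ be admissible.
\begin{enumerate}
\item At cost $0$, we can achieve that a given $H$-isotropic $M$-variety has a rational point.
\item At cost $2$, we can achieve that a given $b\in M^\times$ is radical.
\item At bounded cost, we can achieve that a given value over $M$ of the Pfister form of $\sigma$ is, up to a square, a value over $E$. If $\sigma_M=0$, we can achieve $\sigma_E=0$ at bounded cost.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply Lemma \ref{isotropic}(1) to a model of an $H$-isotropic component of the Weil restriction to $E$.

(2) After a birational modification, the line $Eb$ extends to a line subbundle of $\cA'$. Let $b_0$ be a local generator and put $N=[M:E]$. Let $U_0\subset U$ be the open set where $b_0$ is invertible and the image of $b_0^N/N_{M/E}(b_0)$ in $\cA'/\cO$ is non-zero. This image does not depend on $b_0$, so $\eps=0$ on $U_0$. By localization, $\eps$ comes from varieties $U'$ mapping to the complement of $U_0$. If the cover is connected over $U'$, then $b_0$ is invertible on its generic fiber, and so $b_0^N\in L(U')$. The specialization of $b$ is $b_0$ times an element of $L(U')$.

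(3) We show that a point $(x_0:\dots:x_m)\in\PP^m(M)$ can be made $E$-rational at bounded cost. After a birational modification it extends to a morphism from the cover. The class $\eps^m$ vanishes on the open set where $x_0$ is invertible and $(x_i/x_0)_i$ has non-zero image in $(\cA'/\cO)^m$. Over the complement, the point is rational or lies in the hyperplane $x_0=0$. Conclude by induction on $m$.

Apply this to a vector representing the given value, or to an isotropic vector. The limit line is $E$-rational. If it is isotropic, then $\sigma_E=0$. Otherwise the form takes on it the specialization of the given value, up to a square.
\end{proof}

By (1) and specialization, we may use Corollary \ref{slices}, Proposition \ref{annihilator} (both with $H$ in place of $h$) and our inductive assumption as if they held over $M$ itself. By (3), we may assume that $\sigma_M\neq0$. All classes in the next two lemmas have degree at most $n$.

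\begin{lemma}\label{quadratic}
Let $M_1$ be radical, let $y\in M_1$ be radical, and let $M_2=M_1(\sqrt y)$ be admissible and quadratic over $M_1$. Each of the following can be achieved at cost $O(H^n)$.
\begin{enumerate}
\item A given class over $M_2$ has the form $\theta+(\sqrt y)\theta'$, with $\theta,\theta'\in k_*(M_1)$.
\item A given class over $M_1$ killed by $(y)$ lies in $(-y)k_*(M_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Make the length of the class at most $H^{n-1}$, and make all its entries radical. They then lie in $M_1^\times\cup\sqrt y\,M_1^\times$. Expand, using $(\sqrt y)^2=(\sqrt y)(-1)$ in $k_2$.

(2) By \eqref{exact} the class is a corestriction from $M_2$. Apply (1) and the formula $\cores(\theta+(\sqrt y)\theta')=(-y)\theta'$.
\end{proof}

\begin{lemma}\label{basic}
Let $M$ be admissible and radical, of degree at most $2^k$. Write $X(M)$ as a direct sum of cyclic groups generated by $y_1,\dots,y_m$, of orders $2^{e_i}\geq2$. Put $w_i=y_i^{2^{e_i}}$, and let $\fa\subset k_*(E)$ be the ideal generated by the $(w_i)$.

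Let $z\in k_j(E)$, and suppose that $z_M$ is a $\sigma$-sum of size $S_1$ plus a class of length $S_2$. At cost $O(S_1+S_2+k^2H^n)$, we can achieve that $z$ has the same description over $E$ modulo $\fa$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{moves}(3) to the first entries of the $\sigma$-sum, and make all other entries radical. Each of the latter is an element of $E$ times a monomial in the $y_i$. Drop these monomials and subtract the resulting expression from $z$. We may thus assume that $z_M$ lies in the ideal generated by the $(y_i)$, and we must achieve $z\in\fa$.

We go down one quadratic step at a time. Let $y=y_1^2$ and $M_1=E(y,y_2,\dots,y_m)$. By Lemma \ref{quadratic}(1), applied to the $m$ coefficients,
$$z_M=(y_1)\theta+\sum_{i>1}(y_i)\theta_i,\qquad\theta,\theta_i\in k_*(M_1).$$
Taking the corestriction gives $(-y)\theta=0$. By Lemma \ref{quadratic}(2) we can achieve $\theta\in(y)k_*(M_1)$, so that $\theta_M=0$. By \eqref{exact}, $z_{M_1}$ lies in the ideal generated by $(y),(y_2),\dots,(y_m)$. Repeat with a generator that is not yet in $E$. There are at most $k$ steps.
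\end{proof}

\begin{lemma}\label{etale}
Suppose that the generic fiber $M$ of $Z\to U$ is a tower of at most $k$ quadratic extensions and has a solution of size $S$. Then a solution of size $S'$ over $E$ can be achieved at cost $S'H^n$, where $S'$ is quasi-polynomial in $\ell+S+k$.
\end{lemma}

\begin{proof}
Make the successive square roots that define the tower radical. They still generate it, since each changes sign under the involution of its step. So $M$ is radical. Let $w_1,\dots,w_m$ be as in Lemma \ref{basic}.

For $I\subset[1,m]$ put $w_I=\prod_{t\in I}(w_t)$, and let $\fa_i\subset k_*(E)$ be generated by the $w_I$ with $\#I=i$. Consider the admissible fields
$$M_I=E(\sqrt{w_t}:t\notin I),\qquad M^I=M_I(\sqrt{-w_t}:t\in I).$$
The ideal $\fa^I$ that Lemma \ref{basic} attaches to $M^I$ is generated by the $(w_t)$, $t\notin I$, and the $(-w_t)$, $t\in I$. So $w_I\fa^I\subset\fa_{\#I+1}$. Applying Lemma \ref{quadratic}(2) once for each $t\in I$, we can achieve the following for a given class $\theta$ over $M_I$:
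\begin{equation}\label{cancel}
w_I\theta=0\quad\Longrightarrow\quad\theta_{M^I}=0.
\end{equation}

\medskip\noindent
{\bf Type (D).}
Write $b=\sigma z$ with $z\in k_d(L)$. We construct classes $z^{(i)}\in k_d(E)$, of lengths $S_i$, such that $z-z^{(i)}\in\ker\sigma+\fa_i$.

Over $M$, the class $z$ differs from the given solution by an element of $\ker\sigma$. By Proposition \ref{annihilator}, this element is a $\sigma$-sum of size $O(H^n)$. Lemma \ref{basic} gives $z^{(1)}$, with $S_1\leq S$.

Suppose that $z-z^{(i)}\equiv\sum_{\#I=i}w_Iz_I$ modulo $\ker\sigma$, where $1\leq i\leq d$. Over $M_I$ we have
$$b-\sigma z^{(i)}=\sigma w_Iz_I.$$
This is a problem of type (D) for the symbol $\sigma w_I$, of degree $d-i$ and length $\ell+S_i$. Let $z_I'$ be a solution over $M_I$ of quasi-polynomial size. By \eqref{cancel}, $\sigma(z_I-z_I')=0$ over $M^I$.

So over $M^I$ the class $z_I-z_I'$ is a $\sigma$-sum of size $O(H^n)$. (If $i=d$ it is zero, since $\sigma\neq0$ there.) By Lemma \ref{basic}, $z_I\equiv z_I''$ modulo $\ker\sigma+\fa^I$, where $z_I''$ is defined over $E$ and is no longer than $z_I'$. Put $z^{(i+1)}=z^{(i)}+\sum w_Iz_I''$.

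The ideal $\fa_{d+1}$ is zero in degree $d$, so $z^{(d+1)}$ is a solution.

\medskip\noindent
{\bf Type (A).}
We construct $\sigma$-sums $\gamma^{(i)}$ over $E$, of sizes $S_i$, with $\gamma-\gamma^{(i)}\in\fa_i$. Lemma \ref{basic} gives $\gamma^{(1)}$.

Suppose that $\gamma-\gamma^{(i)}=\sum_{\#I=i}w_Iz_I$. Over $M_I$ the left side equals $w_Iz_I$. This is a problem of type (D) for the symbol $w_I$, of degree $d-i$ and length $\ell+S_i$. Let $z_I'$ be a solution of quasi-polynomial size. Over $M_I$ we have $w_I(z_I-z_I')=0$ and $w_I\sigma z_I'=0$. By \eqref{cancel}, $z_I=z_I'$ and $\sigma z_I'=0$ over $M^I$.

If $i=d$, then $z_I'=0$. Otherwise we have a problem of type (A) of degree $d-i$, so $z_I'$ is a $\sigma$-sum of quasi-polynomial size over $M^I$. By Lemma \ref{basic}, $z_I$ is congruent modulo $\fa^I$ to a $\sigma$-sum $\gamma_I$ of the same size over $E$. Put $\gamma^{(i+1)}=\gamma^{(i)}+\sum w_I\gamma_I$. Then $\gamma=\gamma^{(d+1)}$.

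\medskip
In both cases there are at most $n$ stages, each with at most $k^n$ subsets $I$. So $S_{i+1}$ is quasi-polynomial in $\ell+S_i+k$, and $H$ does not enter the sizes. The cost for each $I$ is a quasi-polynomial quantity times $H^n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{round}]
Let $S'$ and $c=S'H^n$ be as in Lemma \ref{etale}. Let $Z\to Y$ be a finite flat cover of a smooth connected projective variety, with $Z$ mapping to $V$. Suppose that its generic fiber has a point of degree at most $2^i$, where $i\leq k$. We claim that, after localization at $\fp_H$, the class $\eps^{ic}$ is a sum of push-forwards from smooth projective varieties that carry size $S'$. The proposition follows by integrating and enlarging $S'$.

For $i=0$, the variety $Y$ itself carries size $S$. Let $i>0$. After an extension of $L(Y)$ of odd degree, which costs nothing, some point of the generic fiber has as residue field a tower of at most $i$ quadratic extensions. After a birational modification, this point defines a locally free quotient algebra $\cA'$ of $\cA$. The Euler class of $\cA'/\cO$ divides $\eps$, so we may assume that $\cA'=\cA$.

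Apply Lemma \ref{etale} over the open set $U\subset Y$ where the cover is \'etale, and compactify the resulting varieties over $Y$. By localization, $\eps^c$ is a sum of push-forwards of the required kind and of push-forwards from varieties mapping to $Y\setminus U$. Over each of the latter the generic fiber is non-reduced, so it has a point of degree at most $2^{i-1}$. Conclude by induction on $i$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first prove Theorem \ref{short}. So we assume that $2$-generic splitting varieties exist in degrees at most $n$, and we keep the assumptions of \S\ref{descent}. In this section we replace $\LL$ by $\LL\otimes\Z_{(2)}$.

A solution of size $S$ is given by at most $(n+1)S$ field elements. These are the entries of the symbols and, in type (A), the coordinates of vectors representing the values of the binary form of $\sigma$. They are subject to one \emph{relation}: a certain class of degree at most $n$ and length at most $\ell+S$ must vanish.

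\begin{lemma}\label{saturated}
If $H=3(n+\ell+S)$, then $J_S\LL_{\fp_H}\cap\LL=J_S$.
\end{lemma}

\begin{proof}
Let $V$ be connected and carry size $S$. Let $L_0\subset L(V)$ be generated over $L$ by the elements that define the solution. By Proposition \ref{bound}, the relation has a $2$-generic splitting variety over $L_0$ of dimension at most $4^{n+\ell+S}$. Let $V_0$ be a smooth projective model of it over $L$. Then $V_0$ carries size $S$, and
$$\dim V_0\leq(n+1)S+4^{n+\ell+S}<2^H-1.$$
Some smooth projective cover of $V$ of odd generic degree maps to $V_0$. So $J(V)\subset J(V_0)$. By \eqref{degree}, $J_S$ is generated in dimensions below $2^H-1$.

Write $\LL$ as a polynomial ring over its subring $\LL_0$ generated in these dimensions. Then $\LL/J_S$ is a polynomial ring over a graded quotient of $\LL_0$. An element outside $\fp_H$ has a coefficient in $\LL_0$ with odd constant term, and such a coefficient is not a zero divisor in the quotient. By McCoy's theorem, the element is not a zero divisor in $\LL/J_S$.
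\end{proof}

Combining Lemma \ref{saturated} with Proposition \ref{round}, we get an increasing quasi-polynomial function $f$, with $f(x)\geq x$, such that
\begin{equation}\label{step}
\cT(k)\subset J_g\quad\text{whenever $V$ carries size $S$ and }g\geq f(\ell+S+k).
\end{equation}

\begin{proof}[Proof of Theorem \ref{short}]
We use induction on $d$, the case $d=0$ being trivial. Let $h\geq\max(n,2)$ satisfy $2^h\geq\ell$. We fix $h$ below.

By Corollary \ref{slices}(1) or Proposition \ref{annihilator}, there is a solution of size $S_0=O(h^n)$ over an $h$-isotropic extension. Let $m\leq n$ be the degree of its relation, and let $\phi$ be the sum of the Pfister forms of the symbols in the relation. Then $\dim\phi\leq2^n(\ell+S_0)$ and $\phi\in I^{m+1}$.

Over a further $h$-isotropic extension, write $\phi$ as in Corollary \ref{slices}(2). This Witt equivalence is an isometry between forms of dimension $O(h^{2n+2}2^h)$. Take the subfield generated over $L$ by the elements defining the solution, the entries of the Pfister forms and of the other diagonal forms, and the matrix of the isometry. Over it we still have $\phi\in I^{m+1}$, so the relation holds. We obtain an $h$-isotropic variety $V$ that carries size $S_0$, with
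$$\dim V\leq\kappa4^h,\qquad\kappa=O(h^{4n+4}).$$
By \eqref{degree}, $J(V)\setminus\fq_h$ has an element of dimension at most $\kappa4^h$.

Put $\lambda=2^{h+8\kappa}$, and choose $s>8\kappa$ with $2^s\geq f(2^{h+1}+8\lambda)$. We can take $s$ polynomial in $h$. Now fix $h$ such that
$$f(\ell+S_0+16\kappa+s)\leq2^{h-2}.$$
Since $f$ is quasi-polynomial, we can take $h$ polynomial in $\log(\ell+2)$.

Apply Corollary \ref{rounds}(1) and \eqref{step}, with $g=2^{h-2}$. We get $h'\geq h+s$ and a variety $V'$ that carries size $2^{h-2}$, such that $J(V')\setminus\fq_{h'}$ has an element of dimension at most $\lambda2^{h'}$.

We have $\lambda\leq2^{h'-1}$ and $2^s\leq2^{h'-2}$. So we can apply Corollary \ref{rounds}(2) and \eqref{step} to $V'$ and $h'$, with $g=2^s$. It follows that $J_{2^s}$ contains an odd integer. This means that there is a solution of size $2^s$ over an extension of odd degree. Finally, $2^s$ is quasi-polynomial in $\ell$.
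\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{bound} it suffices to prove existence. For $n=1$ take the spectrum of a quadratic \'etale algebra. Assume existence in degrees at most $n$, and let $\alpha\in k_{n+1}(F)$. Note that a class which vanishes at the generic points of a smooth variety vanishes at all its points. It therefore vanishes over every field over which the variety has a point of odd degree.

Suppose first that $\alpha=(a)\gamma$, where $a$ is a non-square. Let $S$ be the bound of Theorem \ref{short} for the length of $\gamma$, and put
$$T=(R_{F(\sqrt a)/F}\Gm\times\Gm^{n-1})^S.$$
This torus parametrizes $(a)$-sums of size $S$. Let $\tau$ be the generic one. Let $Z$ be a smooth projective model over $F$ of a $2$-generic splitting variety of $\gamma-\tau\in k_n(F(T))$. Then $\alpha$ vanishes at the generic points of $Z$.

Conversely, let $\alpha_E=0$. By Theorem \ref{short}, over an extension of $E$ of odd degree there is a point of $T$ at which $\gamma=\tau$. By Hensel's lemma this equality also holds at a generic lifting of the point. So $Z$ has a point of odd degree over a Laurent series field, and hence over $E$.

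For general $\alpha$ we use induction on the length. Let $a$ be an entry of a symbol in a shortest expression for $\alpha\neq0$. Over $F(\sqrt a)$ the class is shorter, so it has a $2$-generic splitting variety. Let $Z'$ be its Weil restriction to $F$. By \eqref{exact}, $\alpha$ is divisible by $(a)$ over the function field of each component of $Z'$. There it has a $2$-generic splitting variety by the first case. Let $Z$ be the disjoint union of smooth projective models over $F$ of these varieties. Again $\alpha$ vanishes at the generic points of $Z$.

If $\alpha_E=0$, then $Z'$ has a point over a maximal algebraic extension of $E$ of odd degree, hence over a finite one. A generic lifting of this point embeds the function field of a component of $Z'$ into a Laurent series field over which $\alpha$ vanishes. So $Z$ has a point of odd degree over that field, and hence over $E$.
\end{proof}

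\section{Pfister numbers}\label{numbers}

The varieties of Theorem \ref{main} can be chosen uniformly. For $t\in\Gm^{n\ell}(E)$, let $\alpha(t)\in k_n(E)$ be the sum of the $\ell$ symbols whose entries are the coordinates of $t$.

\begin{cor}\label{uniform}
There is a projective morphism $\mathcal Z\to\Gm^{n\ell}$ over $\Q$ with the following property. For every field $E$ of characteristic $0$ and every $t\in\Gm^{n\ell}(E)$, one has $\alpha(t)=0$ if and only if the fiber $\mathcal Z_t$ has a point of odd degree.
\end{cor}

\begin{proof}
Take a $2$-generic splitting variety at the generic point of $\Gm^{n\ell}$. Let $\mathcal Z$ be a model of it that is smooth over $\Q$ and projective over $\Gm^{n\ell}$. The class vanishes at all points of $\mathcal Z$ by specialization. The converse follows from a generic lifting of $t$ and the valuative criterion of properness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pfister}]
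We begin with characteristic $0$. If the theorem fails, there are fields $F_i$ without proper extensions of odd degree, and forms $\phi_i\in I^n(F_i)$ of one fixed dimension, whose Pfister numbers tend to infinity. Let $F$ be a non-principal ultraproduct of the $F_i$, and let $\phi$ be the resulting form. It has even dimension.

Suppose that $\phi\in I^j(F)$, where $1\leq j<n$. Write $\phi$ as a signed sum of $j$-fold Pfister forms, and let $\alpha(t)\in k_j(F)$ be the sum of their symbols. The same expression holds over almost all $F_i$. There $\alpha(t_i)=0$, since $\phi_i\in I^{j+1}(F_i)$. By Corollary \ref{uniform}, the fiber $\mathcal Z_{t_i}$ has a point of odd degree, which is rational. So $\mathcal Z_t(F)\neq\emptyset$. Hence $\alpha(t)=0$ and $\phi\in I^{j+1}(F)$.

Thus $\phi\in I^n(F)$, and $\phi$ is a signed sum of some number $N$ of $n$-fold Pfister forms. The same then holds for almost all $\phi_i$, a contradiction.

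Now let $F$ have odd characteristic $p$. Finite purely inseparable extensions have odd degree, so we may assume that $F$ is perfect. Let $F'$ be obtained from the fraction field of the ring of Witt vectors of $F$ by adjoining a compatible system of $2$-power roots of $p$. It is henselian, with residue field $F$ and $2$-divisible value group.

An extension $E'/F'$ of odd degree also has $2$-divisible value group, and its residue field $E$ has odd degree over $F$. Reduction identifies $W(E')$ with $W(E)$, and matches the $n$-fold Pfister forms. So the result for a lift of $\phi$ to $F'$ gives the result for $\phi$.
\end{proof}

\end{document}
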